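\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs,microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tube}{\operatorname{Tube}}
\newcommand{\scrP}{\mathscr{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}

\title[Free-product-by-cyclic groups with residually finite factors]{Cubulating free-product-by-cyclic groups with residually finite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

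\begin{abstract}
Let $\phi$ be a relatively atoroidal automorphism, without twinned subgroups, of a finitely generated torsion-free group $H_1*\dots*H_k*F_r$. We give a short proof, without train tracks, that the mapping torus of $\phi$ is relatively cubulated when the $H_i$ are residually finite. This is the theorem of Dahmani and Krishna with irreducibility removed and residual finiteness added. We do not recover their statement for arbitrary factors. The argument includes a new proof that hyperbolic free-by-cyclic groups are cubulated. We also describe what appears to be a gap in the earlier construction of walls.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a free group of finite rank. A theorem of Hagen and Wise asserts that every hyperbolic group $F\rtimes\Z$ acts geometrically on a CAT(0) cube complex; see \cite{HW16} for irreducible monodromy and \cite{HW15} in general. Dahmani and Krishna \cite{DK} extended the irreducible case to automorphisms of free products, for which one asks for a relative cubulation. With Mutanguha, they deduced that all hyperbolic hyperbolic-by-cyclic groups are cubulated \cite{DKM}. These papers all rest on one construction of walls, carried out in the mapping torus of a (relative) train track map.

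Here we build different walls, in a finite cover of the fibre, using only the hyperbolicity of the mapping torus. We pass from free groups to free products by Dehn filling.

\subsection{Main result}

Let $G=H_1*\dots*H_k*F_r$, with $F_r$ free of rank $r$ and each $H_i$ nontrivial. Let $\phi$ be an automorphism permuting the conjugacy classes of the $H_i$, and let $\Gamma=G\rtimes_\phi\Z$. The \emph{suspension} of $H_i$ is its normaliser in $\Gamma$, a group of the form $H_i\rtimes\Z$. We write $\scrP$ for a set of representatives of the conjugacy classes of suspensions.

We call $\phi$ \emph{relatively atoroidal} if every nontrivial element with $\phi$-periodic conjugacy class is conjugate into some $H_i$. It has \emph{twinned subgroups} if some element of $\Gamma\setminus G$ normalises two distinct subgroups, each conjugate to one of the $H_i$. Following Einstein and Groves \cite{EG20}, the pair $(\Gamma,\scrP)$ is \emph{relatively cubulated} if $\Gamma$ acts cocompactly on a CAT(0) cube complex in such a way that the members of $\scrP$ are elliptic, and each infinite cell stabiliser has finite index in a conjugate of one of them.

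\begin{theorem}\label{thm:main}
Let $G=H_1*\dots*H_k*F_r$ be finitely generated and torsion-free, with $k+r\geq3$ and each $H_i$ nontrivial and residually finite. If $\phi$ is relatively atoroidal and has no twinned subgroups, then $(G\rtimes_\phi\Z,\scrP)$ is relatively cubulated.
\end{theorem}

\emph{This falls short of \cite[Theorem 1.1]{DK}, which does not assume that the factors are residually finite.} We need only one sufficiently large finite quotient of each factor (Remark \ref{rem:one}), but we cannot do without it. In the other direction, \cite{DK} assumes that $\phi$ is fully irreducible, and we do not. Theorem \ref{thm:main} covers every case in which $G$ is residually finite, and so the separability statement \cite[Corollary 1.3]{DK} follows from it as before.

Most of the work goes into the following statement. Throughout, \emph{virtually special} means virtually the fundamental group of a compact special cube complex.

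\begin{theorem}\label{thm:free}
If $F$ is free of finite rank and $F\rtimes\Z$ is hyperbolic, then $F\rtimes\Z$ is virtually special.
\end{theorem}

No result of \cite{HW15,HW16,DK,DKM} is used in the proofs.

\subsection{Method}

As in the earlier papers, the model is the cut-and-cross-join construction of Cooper, Long and Reid \cite{CLR}, which Dufour used to cubulate fibred $3$-manifolds \cite{Duf}. One finds, in a finite cover of the fibre, a curve disjoint from its image under a power of the monodromy. One then cuts along both curves and reglues crosswise.

For us the fibre $F$ carries a sequence of tree structures $T_m$, and a curve is replaced by the partition of $F$ defined by an edge. We take edges of $T_n$ and of $T_{-n}$, and enclose each of their partitions in a finite subtree of $T_0$, called a tile. Gluing tiles to form a finite cover of a rose, as in Stallings' proof of Hall's theorem \cite{Sta}, makes the partitions pairwise nested. Cross-joining then produces walls.

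Such a wall is quasiconvex unless it follows a leaf of an ending lamination with heights bounded on the wrong side. We glue the tiles so that this never happens. One part of the gluing is prescribed and the rest is random. A signed count shows that the walls cut every element outside $F$, so the dual cube complex has free cell stabilisers. A theorem of Groves and Manning then gives Theorem \ref{thm:free}. The idea that their theorem removes the need for a ubiquitous family of walls comes from \cite[\S1.2]{GM23}.

For Theorem \ref{thm:main}, we replace the $H_i$ by large finite quotients. The resulting Dehn filling of $\Gamma$ is virtually free-by-cyclic, hence virtually special. After a second filling we find walls in the quotient and lift them to $\Gamma$. This is a coarse version of the filling and drilling argument of Cooper and Futer \cite[\S4]{CF}. The opposite implication, from a relative cubulation to virtually special fillings, is in \cite{EG22}. The preprint \cite[\S3]{OAI} also fills twice in order to carry cubical information back to the unfilled group, by other means.

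Thus we need no train tracks, limit trees, approximations or saturations of walls, and no case analysis of boundary points. In exchange we use the general theory of virtually special groups \cite{Agol,Wise}, through the statements collected in Section \ref{sec:tools}.

\subsection{The earlier walls}\label{sec:gap}

The walls of \cite{DK} are built without finite covers, so they would be the natural way to treat arbitrary factors. The following difficulty prevents us from using them. We keep the terminology of \cite[\S4.1]{DK}, where the construction of \cite{HW16} is reproduced, and take $G$ to be free. Nothing later depends on this subsection.

Let $d$ be a primary bust near a fixed interior point of an edge of $T_0$, and let the tunnel length $L$ be large. Then $d$ lies in a segment $I$ of that edge bounded by two consecutive secondary busts. The image $J=f^L(I)$ crosses one turn, and its endpoints $q,q'$ are endpoints of primary busts. The two nuclei in $I$, on either side of $d$, are attached to the levels at $q$ and $q'$.

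The number of segments $I'$, interior to edges, that $f^L$ maps onto $J$ tends to infinity with $L$. Since $G$ acts freely, at most one of them for each orbit of primary busts contains a primary bust. Any other $I'$ is a single nucleus, and it joins the level at $q$ to the level at $q'$. Hence both slopes at $d$ belong to the same immersed wall.

The approximations of these two slopes fellow-travel for length $L$. Together with $f^L(d)$ they form a circuit. So the ladder overlap property \cite[Definition 4.5]{DK} fails for families with long tunnels, and the approximations are not trees, contrary to what is needed in \cite[Proposition 4.7 and Theorem 4.16]{DK}. We do not see how to repair this without a finite cover.

\subsection{Questions}

In view of the above, we regard the remaining case of \cite[Theorem 1.1]{DK} as open.

\begin{question}
Does Theorem \ref{thm:main} hold without residual finiteness? In particular, does it hold when $G$ is a free product of three infinite simple groups?
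\end{question}

\section{The trees of the fibre}\label{sec:trees}

In this section and in Section \ref{sec:walls}, the group $\Delta=F\rtimes\langle t\rangle$ is hyperbolic, and $F$ is free on a finite nonempty set $A$.

\subsection{Half-trees and tubes}

For $g\in F$ put $h(gt^m)=m$ and $p(gt^m)=g$. We call $h$ the \emph{height}. Identifying $F$ with $\Delta/\langle t\rangle$ gives an action of $\Delta$ on the set $F$, for which $p$ is equivariant.

The pairs $(x,xa)$ with $h(x)=m$ and $a\in A^{\pm1}$ are the oriented edges, labelled $a$, of a tree $T_m$. We have $\gamma T_m=T_{m+h(\gamma)}$. The map $p$ identifies the vertex set of every $T_m$ with $F$. So an edge $e=(x,xa)$ of any of these trees splits the same set $F$ into two \emph{half-trees} $e^-\ni p(x)$ and $e^+\ni p(xa)$. Its \emph{tube} is
\[
\Tube(e)=\{y\in\Delta : e\text{ separates }p(y)\text{ from }p(yb)\text{ for some }b\in A^{\pm1}\}.
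\]
The only points of the tube at height $h(x)$ are $x$ and $xa$.

Let $\kappa$ bound the lengths of the words $t^{\pm1}at^{\mp1}\in F$, for $a\in A$. Give $\Delta$ the word metric $d$ for the generators $vt^iw$, where $|i|\leq1$ and $v,w\in F$ have length at most $\kappa$. Then $h$ is $1$-Lipschitz. A path along which $h$ is strictly increasing or strictly decreasing is therefore a geodesic, and we call it \emph{monotone}. In Sections \ref{sec:trees} and \ref{sec:walls}, the constants implied by $O(\cdot)$ depend only on $\Delta$, $A$, $t$ and $\kappa$.

\begin{lemma}\label{lem:tube}
Let $x$ be an endpoint of an edge $e$.
\begin{enumerate}
\item Each $y\in\Tube(e)$ with $h(y)\neq h(x)$ is joined to $x$ by a monotone geodesic in $\Tube(e)$.
\item Each path from $p^{-1}(e^-)$ to $p^{-1}(e^+)$ passes within $1$ of $\Tube(e)$.
\item If $z\in\partial\Delta$ is a limit point of both $p^{-1}(e^-)$ and $p^{-1}(e^+)$, then there is a monotone ray from $x$ to $z$.
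\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $h(y)<h(x)$, the other case being symmetric. If $e$ separates $p(y)$ from $p(yb)$, it separates $p(yt)$ from $p(ybt)$. The points $yt$ and $ybt$ are joined in $T_{h(y)+1}$ by a path of length at most $\kappa$, and some edge of this path changes side. Both endpoints of that edge lie in the tube and are adjacent to $y$. Repeat this until height $h(x)$, where the edge found is $e$.

(2) Some step of the path changes side. Spell the generator $vt^iw$ of that step letter by letter. The change occurs at a letter of $A^{\pm1}$, and every prefix has length at most $1$.

(3) Take points of $p^{-1}(e^-)$ and of $p^{-1}(e^+)$ converging to $z$. The geodesics between them converge to $z$, so $z$ is a limit of points of the tube by (2). Take a limit of the geodesics given by (1).
\end{proof}

\subsection{Leaves}

Let $\partial^+\Delta$ and $\partial^-\Delta$ be the sets of endpoints of increasing and of decreasing monotone rays. They are disjoint, because asymptotic rays stay a bounded distance apart. The letter $\eps$ always denotes a sign.

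\begin{defn}
Two subsets $X,Y\subset F$ are \emph{$\eps$-linked} if $p^{-1}(X)$ and $p^{-1}(Y)$ have a common limit point in $\partial^\eps\Delta$. For a reduced path $\omega=e_1\cdots e_j$ in some $T_m$, put $\omega^-=e_1^-$ and $\omega^+=e_j^+$. We call $\omega$ an \emph{$\eps$-leaf} if $\omega^-$ and $\omega^+$ are $\eps$-linked.
\end{defn}

Linking persists when the sets are enlarged. A set linked with a finite union is linked with one of its terms. Subpaths, reverses and $\Delta$-translates of $\eps$-leaves are $\eps$-leaves.

Our leaves play the part of finite segments of Mitra's ending laminations \cite{Mit}. The next lemma replaces the fact, from \cite{BFH}, that long legal segments survive the iteration of a train track map.

\begin{lemma}\label{lem:stretch}
There is $\ell_0\geq1$ with the following property. If $\omega\subset T_m$ is an $\eps$-leaf of length at least $\ell_0$ and $n\geq1$, then at least $n$ edges of $T_{m-\eps n}$ separate $\omega^-$ from $\omega^+$.
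\end{lemma}

\begin{proof}
We may take $m=0$ and $\eps=-$. Let $x_-,x_+$ be the endpoints of $\omega$, and let $z\in\partial^-\Delta$ witness the linking. Assuming that fewer than $n$ edges of $T_n$ separate $\omega^-$ from $\omega^+$, we bound the length of $\omega$.

The convex hulls of $\omega^-$ and $\omega^+$ in $T_n$ contain vertices $v_-$ and $v_+$ with $d(v_-,v_+)<n$. An edge of the hull at $v_\pm$ separates two points of $\omega^\pm$, hence two points of $\omega^\pm$ that are adjacent in $T_0$. Its tube therefore contains a point $y_\pm\in\omega^\pm$ of height $0$, which is joined to $v_\pm$ by a monotone geodesic. We have $h\geq0$ on three sides of the quadrilateral $y_-v_-v_+y_+$. So $h\geq-O(1)$ on $[y_-,y_+]$.

By Lemma \ref{lem:tube}(2), this geodesic passes within $1$ of points $x'_-$ and $x'_+$ in the tubes of the first and last edges of $\omega$. If $h(x'_\pm)\leq0$, replace $x'_\pm$ by $x_\pm$, which moves it by $O(1)$. Then $h\geq-O(1)$ on $[x'_-,x'_+]$. By Lemma \ref{lem:tube}(1) and (3), there is a decreasing ray $r_\pm$ from $x'_\pm$ through $x_\pm$ to $z$.

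The ideal triangle $x'_-x'_+z$ is $O(1)$-slim. For a suitable $c=O(1)$, the point of $r_-$ at height $-c$ is too low to be close to $[x'_-,x'_+]$, so it is $O(1)$-close to $r_+$. It follows that $d(x_-,x_+)=O(1)$. This leaves finitely many possibilities for the label of $\omega$.
\end{proof}

\begin{lemma}\label{lem:count}
At most $\exp O(\sqrt R)$ words of length $R$ label leaves.
\end{lemma}

\begin{proof}
Let $\omega$ be a leaf of length $R$, and put $j=\lceil\sqrt R\,\rceil$. By Lemma \ref{lem:tube}(3), there are monotone rays from all the vertices of $\omega$ to one point $z$. Two of them that start at most $j$ apart are $O(1)$ apart at time $j+O(1)$, by slimness and because they are synchronised by $h$. Now follow the first ray for that time, cross over to every $j$th ray in turn, and come back along the last one. This joins the endpoints of $\omega$ by a path of length $O(\sqrt R)$. So the label of $\omega$ lies in a ball of radius $O(\sqrt R)$ in $\Delta$.
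\end{proof}

\section{Cubulation criteria and Dehn filling}\label{sec:tools}

We state here the general results that we quote. The \emph{frontier} of a $\{0,1\}$-valued function on the vertices of a graph is the set of endpoints of the edges across which it changes.

A \emph{quasiconvex wall} in a hyperbolic group is a partition into two sides, both invariant under a quasiconvex subgroup $K$, such that the frontier lies in a bounded neighbourhood of $K$ and neither side does. To finitely many orbits of such walls, Sageev \cite{Sag95} associates a dual CAT(0) cube complex. The group maps equivariantly to its vertex set, and the distance between the images of two elements is the number of walls separating them.

\begin{theorem}[{\cite[Theorem 3.1]{Sag97}, \cite[Theorems A and D]{GM23}}]\label{thm:GM}
A hyperbolic group acts cocompactly, with quasiconvex cell stabilisers, on the cube complex dual to finitely many orbits of quasiconvex walls. If the cell stabilisers are virtually special, then so is the group.
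\end{theorem}

\begin{theorem}[\cite{HagW,Min}]\label{thm:sep}
In a virtually special hyperbolic group, every double coset $KgK'$ of quasiconvex subgroups is closed in the profinite topology.
\end{theorem}

Now let $\Gamma$ be finitely generated and hyperbolic relative to a finite collection $\scrP$. A subgroup is \emph{full} if it meets each conjugate of each $P\in\scrP$ in a finite subgroup or in a subgroup of finite index. We write $\Lambda K$ for the limit set of $K$ in the Bowditch boundary $\partial(\Gamma,\scrP)$.

\begin{theorem}[{\cite[Theorem 2.6]{EG20}; \cite{BW} if $\scrP=\emptyset$}]\label{thm:criterion}
Assume that the members of $\scrP$ are one-ended. Assume that for any two distinct points of $\partial(\Gamma,\scrP)$ there is a full relatively quasiconvex codimension-$1$ subgroup $K$ such that the points lie in components of $\partial(\Gamma,\scrP)\setminus\Lambda K$ belonging to different $K$-orbits. Then $(\Gamma,\scrP)$ is relatively cubulated.
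\end{theorem}

Let $\calC$ be the cusped graph of $(\Gamma,\scrP)$, obtained from a Cayley graph by attaching a combinatorial horoball to each peripheral coset \cite{GM08}. It is locally finite and hyperbolic. When the members of $\scrP$ are infinite, its boundary is $\partial(\Gamma,\scrP)$. The \emph{depth} of a vertex is its distance to $\Gamma$. If $D$ exceeds the hyperbolicity constant, the part of a horoball at depth at least $D$ is convex \cite[Lemma 3.26]{GM08}.

A \emph{filling} is a quotient $\bar\Gamma=\Gamma/N$, where $N$ is normally generated by \emph{kernels} $N_P\lhd P$, for $P\in\scrP$. We write $\bar\calC=N\backslash\calC$, and $\pi$ for both quotient maps.

\begin{theorem}[{\cite{GM08,Osin}, \cite[Theorem 2.1 and Proposition 2.3]{AGM09}}]\label{thm:filling}
Let $\Gamma$ be torsion-free. There is $\delta$ such that, for every $\rho$, there is a finite set $B\subset\Gamma\setminus\{1\}$ for which each filling with kernels disjoint from $B$ has the following properties.
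\begin{enumerate}
\item The groups $P/N_P$ embed in $\bar\Gamma$, which is hyperbolic relative to them. Its cusped graph is $\bar\calC$, up to loops and multiple edges.
\item Both $\calC$ and $\bar\calC$ are $\delta$-hyperbolic.
\item The map $\pi$ is isometric on each ball of radius $4\rho$ centred in $\Gamma$.
\end{enumerate}
\end{theorem}

Here (3) follows from the usual statement that $\pi$ is injective on a given finite set, applied to the elements of $\Gamma$ within $16\rho$ of $1$ in $\calC$. The last result is Wise's malnormal special quotient theorem.

\begin{theorem}[{\cite{Wise}, \cite[Corollary 2.8]{AGM16}}]\label{thm:MSQT}
If $\Gamma$ is hyperbolic and virtually special, there are finite index subgroups $\dot P\lhd P$ such that every filling with finite index kernels $N_P\leq\dot P$ is virtually special.
\end{theorem}

\section{Walls in a free-by-cyclic group}\label{sec:walls}

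\subsection{Tiles}

Put $\ell=\ell_0+1$, and let $n$ be a large integer. For $a\in A$ and a sign $\eps$, consider the edge $e_{a,\eps}=(t^{\eps n},t^{\eps n}a)$ of $T_{\eps n}$. By Lemma \ref{lem:tube}(1), only finitely many edges of $T_0$ join its two half-trees. Let $C_{a,\eps}$ be the smallest subtree of $T_0$ containing them.

A \emph{tile} of type $(a,\eps)$ is a finite subtree $\tau\subset T_0$ containing $C_{a,\eps}$. Its \emph{sign} is $\eps$, and its \emph{sides} are the two half-trees of $e_{a,\eps}$. Its \emph{ports} are the oriented edges of $T_0$ that leave $\tau$. As $q$ ranges over the ports, the half-trees $q^+$ partition $F\setminus\tau$, and each of them lies in one side.

The next proposition says that linking with a side takes place only through a few ports, the exits, and that there are many more ports through which a given leaf is forced to change side.

\begin{prop}\label{prop:tiles}
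For large $n$ one can choose a tile of each type, two disjoint sets of ports on each tile, called \emph{exits} and \emph{entrances}, and a reduced path $\omega_q\subset T_0$ of length $\ell$ for each exit or entrance $q$, with the following properties.
\begin{enumerate}
\item If $q$ is an exit of a tile of sign $\eps$, then $\omega_q$ is an $\eps$-leaf beginning with $q$. If $q$ is an entrance, then $\omega_q$ begins with the reverse edge $\bar q$, and $\omega_q^-$ and $\omega_q^+$ lie in different sides.
\item Let $X$ be a side of a tile of sign $\eps$, and $q$ a port with $q^+\cap X=\emptyset$. If $Y\subset q^+$ is $\eps$-linked with $X$, then $q$ is an exit and $Y$ meets $\omega_q^+$.
\item Call the label of $\omega_q$ the \emph{word} of $q$. If $w$ labels an $\eps$-leaf of length $\ell$, then the number of entrances with word $w$ on tiles of sign $-\eps$ exceeds the total number of exits.
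\end{enumerate}
\end{prop}

\begin{proof}
\emph{Exits.} Let $X$ be a half-tree of $e_{a,\eps}$. Consider the reduced paths $\alpha$ of length $\ell$ in $T_{\eps n}$ that begin with this edge, oriented so that $\alpha^-=X$. The set $F\setminus X$ is partitioned into the half-trees $\alpha^+$ and some singletons. The number $M$ of parts does not depend on $n$. Call a part a \emph{target} if it is $\eps$-linked with $X$. Any subset of $F\setminus X$ that is $\eps$-linked with $X$ meets a target.

Let $\widehat X$ be the convex hull of $X$ in $T_0$. For $2\leq i\leq n$, the vertices of $T_0$ at distance at least $i$ from $\widehat X$ form a family $\calY_i$ of disjoint half-trees, one for each vertex at distance exactly $i$. These miss $C_{a,\eps}$, which lies within $1$ of $\widehat X$. If $\alpha^+$ is a target, then $\alpha$ is an $\eps$-leaf, and by Lemma \ref{lem:stretch} the set $\alpha^+$ lies in a single member of $\calY_i$.

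Consider the set of ordered pairs of targets, possibly equal, that lie in a common member of $\calY_i$. It has at most $M^2$ elements and decreases with $i$. So for large $n$ it is the same for some $i$ and $i+\ell-1\leq n$. Take as exits the edges $q$ of $T_0$ such that $q^+$ belongs to $\calY_i$ and contains a target. All the targets in $q^+$ lie in one member of $\calY_{i+\ell-1}$. This member is $\omega_q^+$ for a path $\omega_q$ of length $\ell$ beginning with $q$. Since $X\subset\omega_q^-$, the path $\omega_q$ is an $\eps$-leaf.

Do this for both sides of every type. There are at most $4|A|M$ exits in all, and for each type their half-trees are pairwise disjoint.

\emph{Entrances.} Let $\omega\subset T_0$ be an $\eps$-leaf of length $\ell$ with label $w$, and let $\omega_1$ be $\omega$ without its first edge. By Lemma \ref{lem:stretch}, at least $n$ edges of $T_{-\eps n}$ separate $\omega_1^-$ from $\omega_1^+$. At least $n/|A|$ of them are $F$-translates of the same edge $e_{a,-\eps}$. So there are at least $n/|A|$ elements $g\in F$ for which $e_{a,-\eps}$ separates $g\omega_1^-$ from $g\omega_1^+$.

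For each such $g$, the path $g\omega$ meets $C=C_{a,-\eps}$. The half-tree $g\omega^-$ misses $C$, because every edge meeting it has both ends in $g\omega_1^-$, hence in one side. The initial vertex of $g\omega$ determines $g$ and lies within $\ell$ of $C$. So each component of $T_0\setminus C$ contains boundedly many of the half-trees $g\omega^-$, and the number of components containing one tends to infinity with $n$.

We need $4|A|M+1$ entrances for each of the finitely many pairs $(\eps,w)$. For large $n$ we can choose the paths $g\omega$ so that, for each type, their half-trees $g\omega^-$ lie in distinct components, none of which contains the half-tree of an exit or a singleton target. For each chosen path, let $q$ be the reverse of its first edge and put $\omega_q=g\omega$.

\emph{Tiles.} For each type, the half-trees $q^+$ of the exits and entrances are pairwise disjoint and miss $C_{a,\eps}$. The remaining vertices span a subtree. Choose in it a finite subtree $\tau$ containing $C_{a,\eps}$, the initial vertices of all exits and entrances, and the remaining singleton targets. Then (1) and (3) hold. In (2), the set $Y$ meets a target and misses $\tau$. That target lies in $\omega_{q'}^+$ for some exit $q'$, and $q'=q$ because distinct ports have disjoint half-trees.
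\end{proof}

\subsection{Assembling a finite cover}

Fix $n$ and the tiles. Regard ports as half-edges. Gluing the ports of finitely many copies of the tiles in pairs with inverse labels produces a finite cover, possibly disconnected, of the rose with petals $A$. A path in such a cover is \emph{caught} if it has a subpath that begins by entering a tile through an entrance and reads the word of that entrance.

\begin{prop}\label{prop:cover}
There are an integer $R$ and a finite cover $V$, made of equally many copies of each tile, such that:
\begin{enumerate}
\item each exit is glued to an entrance with the same word on a tile of the opposite sign;
\item if a path in $V$ has the label of a leaf of length $R$, then it or its reverse is caught.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be the disjoint union of the $2|A|$ tiles, and $\nu$ its number of vertices. For $a\in A$, it has equally many ports labelled $a$ and $a^{-1}$. An \emph{$a$-matching} is a bijection between these two sets of ports that obeys (1). Such matchings exist by Proposition \ref{prop:tiles}(3): match the exits one at a time, and then the other ports arbitrarily. There is an entrance to spare for each word, so one pair can be prescribed first:
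\begin{itemize}
\item[($*$)] if $q$ is a port labelled $a^{\pm1}$ that is not an exit, and $w$ labels a leaf of length $\ell$ and begins with the label of $q$, then some $a$-matching pairs $q$ with an entrance with word $w$.
\end{itemize}

Let $R$ be large, and let $\Theta$ be a finite quotient of $F$ in which every nontrivial word of length at most $R$ survives. For each $(\theta,a)\in\Theta\times A$ choose an $a$-matching $\mu_{\theta,a}$, uniformly and independently. The vertex set of $V$ is $U^{(0)}\times\Theta$. There is an $a$-edge from $(v,\theta)$ to $(v',\theta a)$ if there is one from $v$ to $v'$ in $U$, or if $\mu_{\theta,a}$ pairs the $a$-port at $v$ with the $a^{-1}$-port at $v'$. This cover is made of $|\Theta|$ copies of each tile and satisfies (1).

Put $j=\lfloor R/(3\nu)\rfloor$. For a vertex $(v,\theta)$ and a word $w$ labelling a leaf of length $R$, consider the following \emph{bad event}: the path from $(v,\theta)$ labelled $w$ is not caught, although at least $j$ of its first $R-\ell$ steps leave a tile by a port that is not an exit.

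This event depends on $R$ matchings determined by $\theta$ and $w$, one for each step. They are distinct, by the choice of $\Theta$. Reveal them in order. By ($*$), each of the $j$ departures causes the path to be caught with conditional probability at least $1/\nu!$. So the event has probability at most $(1-1/\nu!)^j$.

By Lemma \ref{lem:count}, each matching is involved in at most $\nu R\exp O(\sqrt R)$ bad events. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} says that events of probability at most $\beta$, each independent of the collection of all but $D$ of the others, can be avoided simultaneously if $\mathrm e\,\beta(D+1)\leq1$. Since
\[
(1-1/\nu!)^{j}\cdot\nu R^2\exp O(\sqrt R)\longrightarrow0\qquad(R\to\infty),
\]
we can choose $R$ and $V$ so that no bad event occurs.

Consider a path as in (2). Among any $\nu$ consecutive edges of it, one is a glued pair of ports. So for large $R$ it crosses at least $2j$ glued pairs away from its first and last $\ell$ edges. Two exits are never glued together. Hence either the path or its reverse makes at least $j$ of these crossings by leaving through a port that is not an exit, and is therefore caught.
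\end{proof}

\subsection{Cross-joining}

For each $a\in A$, pair off the tiles of $V$ of type $(a,+)$ with those of type $(a,-)$. Each tile of $V$ remains identified with its model in $T_0$. We write $X^c=F\setminus X$.

Define a graph $\calW$ whose vertices are the triples $s=(\tau,X,\gamma)$, where $\tau$ is a tile of $V$, the set $X$ is a side of $\tau$, and $\gamma\in\Delta$. The \emph{height} of $s$ is $h(s)=h(\gamma)$, and its \emph{core} is the finite nonempty set $c(s)=\gamma(\tau\cap X)\subset F$. Two kinds of edges $\be$ leave $s$. Each has an associated oriented edge in one of the trees $T_m$, whose half-trees and tube we denote by $\be^\pm$ and $\Tube(\be)$.
\begin{itemize}
\item There is a \emph{flat edge} for each port $q$ of $\tau$ with $q^+\subset X$. Suppose that $q$ is glued to the port $q'$ of $\tau'$. Let $X'$ be the side of $\tau'$ containing $(q')^+$, and let $g\in F$ satisfy $gq'=\bar q$. The edge ends at $(\tau',X',\gamma g)$. Its associated edge is $\gamma q$.
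\item There is one \emph{tunnel}. If $\tau$ has type $(a,\eps)$ and partner $\tau'$, the tunnel ends at $(\tau',t^{-2\eps n}X^c,\gamma t^{2\eps n})$. Its associated edge is $\gamma e_{a,\eps}$, oriented so that $\be^+=\gamma X^c$.
\end{itemize}
Both rules are symmetric, and reversing $\be$ exchanges $\be^+$ and $\be^-$. Flat edges preserve height, while the tunnel from a tile of sign $\eps$ changes it by $2\eps n$. At every vertex,
\begin{equation}\label{eq:partition}
F=c(s)\sqcup\bigsqcup_{\be\text{ leaving }s}\be^+.
\end{equation}
So the sets $\be^+$ strictly decrease along any reduced path, and $\calW$ is a locally finite forest.

The group $\Delta$ acts freely on $\calW$ through the last coordinate, with finite quotient. Choose equivariantly a point $x_s\in\Delta$ for each vertex, with $h(x_s)=h(s)$ and $p(x_s)\in c(s)$. Choose also, equivariantly, an endpoint $x_\be$ of the edge associated to each $\be$. It lies at bounded distance from $x_s$ when $s$ is an endpoint of $\be$.

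\subsection{Quasiconvexity}

\begin{lemma}\label{lem:noline}
There is no bi-infinite reduced path $(\be_j)_{j\in\Z}$ in $\calW$ on which $\eps h$ is bounded below, and such that $\be_i^-$ and $\be_j^+$ are $\eps$-linked for all $i\leq j$.
\end{lemma}

\begin{proof}
Given such a path, take a vertex on it minimising $\eps h$, and the maximal subpath of flat edges containing that vertex.

Suppose that this subpath is infinite. After translating it to height $0$, take $R+2$ consecutive edges $\be_i,\dots,\be_j$ in it. Their associated edges lie in order on a reduced path $\omega\subset T_0$ with $\omega^-=\be_i^-$ and $\omega^+=\be_j^+$, so $\omega$ is a leaf. Between them, $\omega$ runs through the trees $\gamma\tau$ given by the intermediate vertices $(\tau,X,\gamma)$. It thus projects to a path in $V$. Apply Proposition \ref{prop:cover}(2) to a subpath of length $R$ avoiding the first and last edges. By Proposition \ref{prop:tiles}(1), there is an intermediate vertex for which $\gamma X$ contains exactly one of $\omega^-$ and $\omega^+$. But both edges of our path at that vertex are flat, so $\gamma X$ contains both.

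The subpath is therefore finite, and lies between two tunnels $\be_i$ and $\be_j$. Translate so that $\be_i$ ends at $s=(\tau,X,1)$. Then $\be_i^-=X^c$, and $\tau$ has sign $\eps$ by minimality. There is only one tunnel at $s$, so $\be_{i+1}$ is the flat edge of some port $q$, and $j\geq i+2$. The set $\be_j^+\subset q^+$ is $\eps$-linked with $X^c$. By Proposition \ref{prop:tiles}(2), the port $q$ is an exit and $\be_j^+$ meets $\omega_q^+$.

By Proposition \ref{prop:cover}(1), the next vertex $s'=(\tau',X',g)$ has a tile of sign $-\eps$, and $\omega_q=g\omega_{q'}$ for an entrance $q'$ of $\tau'$. As $\omega_{q'}^-=(q')^+\subset X'$, we get $\omega_q^+\subset g(X')^c$. So $\be_{i+2}^+$, which contains $\be_j^+$, meets $g(X')^c$. By \eqref{eq:partition}, the edge $\be_{i+2}$ is the tunnel at $s'$. This tunnel decreases $\eps h$, which contradicts minimality.
\end{proof}

\begin{prop}\label{prop:qc}
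The stabiliser of each component $W$ of $\calW$ is quasiconvex in $\Delta$.
\end{prop}

\begin{proof}
For a reduced path $(\be_j)$ in $\calW$ from $s$ to $s'$, write $x_j=x_{\be_j}$. Take a geodesic $\lambda=[x_s,x_{s'}]$ and put $L=\max_jd(x_j,\lambda)$. It is enough to bound $L$ uniformly. Indeed, the $x_j$ run in bounded steps from one end of $\lambda$ to the other, so $\lambda$ then stays close to them. Hence $\{x_s:s\in W\}$ is quasiconvex, and this set is a finite union of orbits of the stabiliser.

Suppose that $L\to\infty$ along a sequence of paths, indexed so that the maximum occurs at $j=0$. The lengths of the paths on both sides of $\be_0$ tend to infinity. After translating and passing to a subsequence, the paths converge to a bi-infinite reduced path $(\be_j)_{j\in\Z}$. Let $y$ be a vertex of $\lambda$ closest to $x_0$.

Fix $j$, and go far enough along the sequence that $L$ is much larger than $d(x_0,x_j)$. By hyperbolicity, the closest points of $\lambda$ to $x_j$ are $O(1)$-close to $y$, and every geodesic from $x_j$ to the $1$-neighbourhood of $\lambda$ passes $O(1)$-close to $y$. Now $\lambda$ runs from $p^{-1}(\be_j^-)$ to $p^{-1}(\be_j^+)$. By Lemma \ref{lem:tube}, one of these geodesics is monotone and lies in $\Tube(\be_j)$. Therefore
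\[
d(y,\Tube(\be_j))=O(1),\qquad |h(y)-h(x_j)|=d(x_j,\lambda)+O(1).
\]

Pass to a subsequence on which $h(y)-h(x_0)$ has constant sign $\eps$ and the monotone geodesics for $j=0$ converge. Then $y$ tends to a point $z\in\partial^\eps\Delta$. By the first estimate, $z$ is a limit point of every $\Tube(\be_j)$, so $\be_i^-$ and $\be_j^+$ are always $\eps$-linked. By the second,
\[
\eps\bigl(h(y)-h(x_j)\bigr)\leq L+O(1)=\eps\bigl(h(y)-h(x_0)\bigr)+O(1).
\]
So $\eps h(x_j)\geq\eps h(x_0)-O(1)$ for all $j$. This contradicts Lemma \ref{lem:noline}.
\end{proof}

\subsection{The two sides of a wall}

Let $W$ be a component of $\calW$, and let $g\in F$. Orient each edge $\be$ of $W$ so that $g\in\be^+$. By \eqref{eq:partition}, a vertex $s$ has no outgoing edge if $g\in c(s)$, and exactly one otherwise. Following the orientation from any vertex $s_0$ therefore leads to a vertex or to an end of $W$, which does not depend on $s_0$.

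Say that an edge \emph{straddles} $m\in\Z$ if exactly one of its endpoints has height less than $m$. Only finitely many edges of the path from $s_0$ straddle $m$. Indeed, such an edge $\be$ separates $p(x_{s_0})$ from $g$, so its tube meets the finite path joining them in $T_m$. Also $|h(x_\be)-m|\leq n$, so Lemma \ref{lem:tube}(1) confines $x_\be$ to a finite set.

We may thus define $u_W(gt^m)=1$ if the heights along the path are eventually less than $m$, and $u_W(gt^m)=0$ otherwise. The definition is $\Delta$-equivariant. For $x\in\Delta$ and $a\in A$ we have
\begin{align}
u_W(xt)-u_W(x)&=\#\{s\in W: h(s)=h(x),\ p(x)\in c(s)\},\label{eq:t}\\
u_W(xa)-u_W(x)&=\sum_\be\bigl(\mathbf 1_{\be^+}(p(xa))-\mathbf 1_{\be^+}(p(x))\bigr),\label{eq:a}
\end{align}
where $\be$ ranges over the tunnels of $W$ that straddle $h(x)$, oriented downwards.

For \eqref{eq:t}, note that a path of eventually constant height must stop at a vertex, because the positive half-trees along a ray of $T_m$ have empty intersection. For \eqref{eq:a}, the edges separating $p(x)$ from $p(xa)$ form the path in $W$ between the corresponding vertices or ends, and the sum telescopes along it.

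\begin{proof}[Proof of Theorem \ref{thm:free}]
We may assume that $F\neq1$. By \eqref{eq:t}, \eqref{eq:a} and Lemma \ref{lem:tube}(1), the frontier of $u_W$ lies in a bounded neighbourhood of $\{x_s:s\in W\}$. In particular, a ball of given radius meets boundedly many of these frontiers.

Sum the two identities over all components $W$. The right side of \eqref{eq:t} adds up to the number $|V^{(0)}|$ of vertices of $V$. The right side of \eqref{eq:a} adds up to $0$, because the tunnels at $(\tau,X,\gamma)$ and $(\tau,X^c,\gamma)$ span the same heights and have complementary half-trees. Hence
\begin{equation}\label{eq:sum}
\sum_W\bigl(u_W(\gamma)-u_W(1)\bigr)=|V^{(0)}|\,h(\gamma)\qquad\text{for all }\gamma\in\Delta.
\end{equation}

Discard those $W$ for which one side of $u_W$ lies in a bounded neighbourhood of the frontier. Such a $W$ contributes to \eqref{eq:sum} only if its frontier passes near $1$ or near $\gamma$, so the sum changes by a bounded amount. By Proposition \ref{prop:qc}, the remaining functions define finitely many orbits of quasiconvex walls. Each wall comes from boundedly many $W$.

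By \eqref{eq:sum}, every element of nonzero height has unbounded orbits in the dual cube complex. So the cell stabilisers lie in $F$. They are quasiconvex in $\Delta$, hence free of finite rank, and Theorem \ref{thm:GM} shows that $\Delta$ is virtually special.
\end{proof}

\section{Cutting closed sets in a virtually special group}

To lift walls from a filling, we need to separate two large sets by a single wall. We combine finitely many hyperplanes using separability, in the spirit of the combination theorems of Gitik \cite{Git} and Baker--Cooper \cite{BC}.

The \emph{$R$-components} of a set of vertices are the classes of the equivalence relation generated by being at distance at most $R$.

\begin{lemma}\label{lem:local}
Given $\delta$ and $\sigma$, there are $R_0\geq2\sigma+1$ and $\sigma'$ with the following property. Let $Z$ be a set of vertices in a $\delta$-hyperbolic graph, and let $R\geq R_0$. If every geodesic of length at most $R$ with endpoints in $Z$ stays within $\sigma$ of $Z$, then the $R$-components of $Z$ are $\sigma'$-quasiconvex.
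\end{lemma}

\begin{proof}
Two points of $Z$ at distance $m\leq R$ are joined by a chain in $Z$ with $m$ steps, each of length at most $2\sigma+1$. So any two points of an $R$-component are joined by a chain with steps of that size. Take one, $(z_i)$, with fewest steps. By minimality,
\[
\min(|i-j|,R)\leq d(z_i,z_j)\leq(2\sigma+1)|i-j|.
\]
For $R_0$ large, this local quasigeodesic is a quasigeodesic with constants depending only on $\delta$ and $\sigma$ \cite[Chapter 3, Theorem 1.4]{CDP}. The Morse lemma gives $\sigma'$.
\end{proof}

\begin{prop}\label{prop:cut}
Let a virtually special hyperbolic group act properly and cocompactly on a connected locally finite graph $\calG$. Let $S_0,S_1$ be disjoint sets of vertices with disjoint limit sets. Then there is a function $u\colon\calG^{(0)}\to\{0,1\}$, equal to $i$ on $S_i$, that is invariant under a quasiconvex subgroup with finitely many orbits on the frontier of $u$.
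\end{prop}

\begin{proof}
Pass to a torsion-free finite index subgroup $\Delta$ acting freely and cocompactly on a CAT(0) cube complex. We work in its $1$-skeleton, with a base vertex $o$. Let $L_0,L_1\subset\partial\Delta$ be the two limit sets. We first find a set $Q$ of vertices that contains every vertex near $L_0$ and no vertex near $L_1$. It will be invariant under a quasiconvex subgroup $K$ that has finitely many orbits on its frontier, and whose limit set misses $L_0\cup L_1$. If $L_1$ is empty, take all the vertices and $K=1$.

Otherwise, let $S$ be the union of $o$ and the geodesic rays from $o$ to $L_0$. Given $\zeta\in L_1$, consider the hyperplanes crossing a ray from $o$ to $\zeta$. The halfspaces beyond them are convex and recede from $o$, so they shrink to $\zeta$. Those hyperplanes that accumulate at $\zeta$ eventually stay uniformly close to the ray, so there are finitely many of them. Hence one of these halfspaces contains all the vertices near $\zeta$, while the closure of its $1$-neighbourhood misses $S\cup L_0$. By compactness, finitely many such halfspaces contain all the vertices near $L_1$. Let $Y_1,\dots,Y_m$ be the vertex sets of the carriers of their hyperplanes, and $K_1,\dots,K_m$ the hyperplane stabilisers. Choose $\sigma$ so that each $Y_i\cup Y_j$ is $\sigma$-quasiconvex and $d(o,Y_i)\leq\sigma$.

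Let $R$ be large. The elements $g$ with $d(o,gY_j)\leq R$ form finitely many cosets $gK_j$. Those with $d(Y_i,gY_j)\leq R$ form finitely many double cosets $K_igK_j$. By Theorem \ref{thm:sep}, there is a finite index subgroup $\Delta'$ such that, for all $g\in\Delta'$,
\[
d(o,gY_j)\leq R\ \Rightarrow\ g\in K_j,\qquad d(Y_i,gY_j)\leq R\ \Rightarrow\ g\in K_iK_j.
\]
In the second case $Y_i\cup gY_j$ is a translate of $Y_i\cup Y_j$. So Lemma \ref{lem:local} applies to $\bigcup_i\Delta'Y_i$. The $R$-component $Z$ containing the $Y_i$ is $\sigma'$-quasiconvex, with $\sigma'$ independent of $R$. It coincides with $\bigcup_iY_i$ in the ball of radius $R$ about $o$.

We claim that the closure of $Z$ misses $S\cup L_0$ when $R$ is large. A common point would lie outside that ball. A geodesic in $S$ from $o$ to it would stay within some distance $\sigma''$ of $Z$, with $\sigma''$ independent of $R$. Its point at distance $R-\sigma''$ from $o$ would then be within $\sigma''$ of $\bigcup_iY_i$. Only finitely many vertices of $S$ have this property, which proves the claim.

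Consider the $\Delta'$-translates of our hyperplanes whose carriers lie in $Z$. Let $Q$ be the set of vertices that none of them separates from $o$. It contains no vertex near $L_1$. By the claim it contains $S$, and every vertex near $L_0$. Its frontier lies within $1$ of $Q\cap Z$.

Let $K\leq\Delta'$ be the subgroup preserving both $Z$ and $Q$. An element of $\Delta'$ taking a point of $Q\cap Z$ into $Q\cap Z$ belongs to $K$, so $K$ has finitely many orbits on $Q\cap Z$. A geodesic with endpoints in $Q\cap Z$ stays in the convex set $Q$ and within $\sigma'$ of $Z$. It is then within $\sigma'$ of $Q\cap Z$, since a path cannot leave $Q$ before meeting $Z$. So $K$ is quasiconvex, and its limit set, which is that of $Q\cap Z$, misses $L_0\cup L_1$.

Finally, pull back $1-\mathbf 1_Q$ by an equivariant quasi-isometry from $\calG^{(0)}$. The resulting function has the required values on $S_0\cup S_1$ outside a finite set $E$. Only finitely many $g\in K$ have $gE\cap(S_0\cup S_1)\neq\emptyset$. As $K$ is residually finite, we may replace it by a finite index subgroup containing none of them other than $1$. Now change the value of the function on $KE$.
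\end{proof}

\section{Separating points of the Bowditch boundary}

\begin{prop}\label{prop:drill}
Let $\Gamma$ be finitely generated, torsion-free, and hyperbolic relative to a finite collection $\scrP$ of one-ended subgroups. There is a finite set $B\subset\Gamma\setminus\{1\}$ with the following property. If some filling with finite index kernels disjoint from $B$ is virtually special, then $(\Gamma,\scrP)$ is relatively cubulated.
\end{prop}

\begin{proof}
Take an integer $\delta\geq1$ as in Theorem \ref{thm:filling}, valid both for slim triangles and for Gromov products. Apply Lemma \ref{lem:local} with $\sigma=10\delta$ to get $R_0$ and $\sigma'$, and put $R=\max(R_0,100\delta)$. Fix an integer $\rho$ much larger than $R$ and $\sigma'$, and let $B$ be given by Theorem \ref{thm:filling}. By a \emph{cusp} we mean the part of a horoball at depth at least $2\rho$. Cusps are convex.

Let $\bar\Gamma$ be a filling as in the statement. Its peripheral subgroups are finite, so it is hyperbolic. It acts properly and cocompactly on the subgraph $\calG\subset\bar\calC$ of depth at most $2\rho$. This subgraph is quasi-isometrically embedded, since each cusp meets it in a connected set of bounded diameter.

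We verify the hypothesis of Theorem \ref{thm:criterion} for distinct points $\xi_-,\xi_+\in\partial\calC$. Let $c$ be a geodesic from $\xi_-$ to $\xi_+$. It does not stay inside one horoball, so after translating we may assume that $c(0)=1$. Then $\pi\circ c$ is a geodesic on $[-\rho,\rho]$. Call its endpoints $y_-$ and $y_+$.

\emph{A wall in the filling.} All Gromov products are based at $1$. Let $S_\pm$ be the set of vertices $x$ of $\calG$ with $(x\mid y_\pm)\geq10\delta$. Since $(y_-\mid y_+)=0$, a point of $S_-$ and a point of $S_+$ have Gromov product at most $2\delta$. So the two sets are disjoint, and so are their limit sets. Proposition \ref{prop:cut} gives a function $\bar u$, equal to $0$ on $S_-$ and to $1$ on $S_+$, and a quasiconvex subgroup $\bar K$ preserving it. Extend $\bar u$ to $\bar\calC$, making it constant on the vertical rays in the cusps.

Let $Y$ consist of the vertices on geodesics joining two points of the frontier of $\bar u$, together with all the cusps that these geodesics meet. It is $\bar K$-invariant and $10\delta$-quasiconvex. We need two more properties.
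\begin{enumerate}
\item[(a)] $\bar K$ has finitely many orbits on $Y\cap\calG$.
\item[(b)] $d(y_\pm,Y)\geq\rho-O(\delta)$.
\end{enumerate}

For (a), note that a cusp on which $\bar u$ is not constant meets the frontier of $\bar u|_\calG$. So each point of the frontier of $\bar u$ lies on a vertical segment starting at bounded distance from $\bar K$. A geodesic between two such points stays near the two segments or near $\bar K$, by quasiconvexity. Its part in $\calG$ is therefore near $\bar K$, and so is the intersection with $\calG$ of any cusp that it meets.

For (b), a point $x$ of the frontier of $\bar u|_\calG$ has $(x\mid y_\pm)\leq10\delta+1$. A bound of the form $O(\delta)$ on this product passes from one point of a cusp to the whole cusp, because two points of a cusp have Gromov product at least $2\rho-O(\delta)$. It also passes from the endpoints of a geodesic to the whole geodesic. So it holds on $Y$, and we conclude with the inequality $d(x,y_\pm)\geq\rho-(x\mid y_\pm)$.

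\emph{Lifting the wall.} Lemma \ref{lem:local} applies to $\pi^{-1}(Y)$. Indeed, take a geodesic of length at most $R$ with endpoints in this set. If it starts at depth at most $2\rho+R$, it projects to a geodesic by Theorem \ref{thm:filling}(3), and so it stays within $10\delta$ of $\pi^{-1}(Y)$. Otherwise it lies in a cusp contained in $\pi^{-1}(Y)$.

Along $c([-\rho,\rho])$ the function $\bar u\circ\pi$ changes an odd number of times, always within $10\delta$ of $1$. Let $Z$ be the $R$-component of $\pi^{-1}(Y)$ in which these changes occur. It is $\sigma'$-quasiconvex. By (b), the points $c(\pm\rho)$ are far from $Z$. Hence the two rays of $c$ beyond them miss $Z$, and $\xi_\pm$ are not in the limit set $\Lambda Z$.

Let $E$ be the set of edges with endpoints in $Z$ across which $\bar u\circ\pi$ changes. On a loop of length at most $R$, all the changes occur in one $R$-component. So such a loop crosses $E$ an even number of times. Filling in the loops of length at most $16\delta$ makes a $\delta$-hyperbolic graph simply connected \cite[III.H.2]{BH}, so the same is true of every loop. There is thus a function $u\colon\calC^{(0)}\to\{0,1\}$ that changes exactly across $E$, unique up to exchanging its values. Let $K$ be the subgroup of $\pi^{-1}(\bar K)$ preserving $Z$ and $u$. It has index at most $2$ in the stabiliser of $Z$ in $\pi^{-1}(\bar K)$.

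Vertices close to a point of $\partial\calC\setminus\Lambda Z$ are joined by geodesics that miss $Z$. So $u$ extends to a locally constant $K$-invariant function on $\partial\calC\setminus\Lambda Z$. Counting the changes along $c$ gives $u(\xi_-)\neq u(\xi_+)$.

\emph{The subgroup $K$.} An element of $\pi^{-1}(\bar K)$ that takes a point of $Z$ into $Z$ preserves $Z$. By (a), the group $K$ therefore has finitely many orbits on the part of $Z$ at depth at most $2\rho$. Geodesics between points of a $K$-orbit in $Z$ stay within $\sigma'$ of $Z$, so outside the horoballs they stay uniformly close to that orbit. This says that $K$ is relatively quasiconvex \cite[(QC-3)]{Hru}.

Let $P$ be the stabiliser of a cusp. If the cusp lies in $Z$, then $P\cap\ker\pi$ preserves $Z$, so $K\cap P$ has finite index in $P$. Conversely, suppose that $K\cap P$ is infinite. Then the fixed point of $P$ lies in $\Lambda Z$. By quasiconvexity $Z$ meets the cusp, and hence contains it. This shows that $K$ is full.

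It also shows that each point of $Z$ is either near $K$, or on a vertical ray from a point near $K$ to a point of $\Lambda K$. So $\Lambda Z=\Lambda K$. Since $u(\xi_-)\neq u(\xi_+)$, the components of $\partial\calC\setminus\Lambda K$ containing $\xi_-$ and $\xi_+$ lie in different $K$-orbits.

Finally, in the Cayley graph of $\Gamma$, the frontier of $u$ lies in a bounded neighbourhood of $K$. The complement of that neighbourhood has finitely many $K$-orbits of components. Elements of $\Gamma$ converging to $\xi_-$ and to $\xi_+$ show that $u$ takes both values arbitrarily far from $K$. So there are two orbits of deep components, and $K$ has codimension $1$. Theorem \ref{thm:criterion} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\phi$ is relatively atoroidal and has no twinned subgroups, $\Gamma$ is hyperbolic relative to $\scrP$, by Dahmani and Li \cite[Theorem 0.2]{DL}. (If $\phi$ permutes the factors, apply their theorem to a power of $\phi$. The group $\Gamma$ normalises the resulting finite index subgroup and permutes its maximal parabolic subgroups, so it acts geometrically finitely on the same boundary.) Each $P=H_i\rtimes\Z$ in $\scrP$ is one-ended, because $H_i$ is finitely generated and infinite. Let $B$ be the set chosen in the proof of Proposition \ref{prop:drill}.

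For each such $P$, residual finiteness provides a characteristic finite index subgroup $N_P$ of $H_i$ disjoint from $B$. The filling with these kernels is
\[
\Gamma_1=(\bar H_1*\dots*\bar H_k*F_r)\rtimes\Z,
\]
where the $\bar H_i$ are finite. By Theorem \ref{thm:filling} it is hyperbolic relative to the virtually cyclic groups $P/N_P$, so it is hyperbolic. The free product in brackets has a characteristic free subgroup $F$ of finite index. Then $F\rtimes\Z$ has finite index in $\Gamma_1$, and $\Gamma_1$ is virtually special by Theorem \ref{thm:free}.

The groups $P/N_P$ are residually finite. By Theorem \ref{thm:MSQT}, the group $\Gamma_1$ has a virtually special filling whose kernels have finite index and miss the images of the sets $B\cap P$. This quotient is also a filling of $\Gamma$, with finite index kernels disjoint from $B$. Proposition \ref{prop:drill} completes the proof.
\end{proof}

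\begin{remark}\label{rem:one}
The set $B$ depends only on $(\Gamma,\scrP)$. So residual finiteness in Theorem \ref{thm:main} can be weakened to the requirement that each $H_i$ have a finite index subgroup disjoint from $B$.
\end{remark}

\end{document}
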